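\documentclass[12pt,a4paper]{article}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{mathpazo}
\usepackage{booktabs}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\E}{{\rm \bf E}}
\newcommand{\calA}{{\cal A}}
\newcommand{\calK}{{\cal K}}
\newcommand{\step}[1]{\bigskip\noindent\textbf{#1}\par\nopagebreak}
\newcommand{\topic}[1]{\bigskip\noindent\textbf{\textsc{#1}}}

\begin{document}

\title{\textbf{The Round Complexity of Optimal Random Selection}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two distrustful players wish to draw a random $n$-bit string, without cryptography or a trusted third party. Goldreich, Goldwasser, and Linial showed in 1991 how to do so in $2n$ rounds so that a cheater hits every set of density $\mu$ with probability $O(\sqrt\mu)$, which is optimal. The best lower bound for this task was about $\log^* n$ rounds. We prove that $\Omega(n)$ rounds are necessary. More generally, for every fixed $r\ge3$, the best guarantee in $r$ rounds is $\Theta(2^{n/(4r-6)})\sqrt\mu$, and iterated cut-and-choose attains it. For weaker guarantees we determine the number of rounds up to an additive constant.
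\end{abstract}

\bigskip
\textsc{keywords}: random selection, cut-and-choose, round complexity, full-information model.

\section{Introduction}

Many procedures call for a random draw whose outcome matters to the parties who carry it out. If nobody is trusted to make the draw, it has to emerge from messages that the parties exchange, and each party can choose her messages to favor the outcomes she likes. When the parties are computationally unbounded, some manipulation cannot be prevented. The designer then has two objectives: to leave each party little influence, and to keep the exchange short.

We study the trade-off between these objectives for two players. The players send messages in turn, and the messages determine one of $N=2^n$ items. One player follows the protocol. The other wants the outcome to fall in a \emph{target set}, which contains a fraction $\mu$ of the items. The designer knows neither the target set nor its density $\mu$.

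\citet{GGL} determined how small the cheater's influence can be. They constructed a protocol in which every target set is hit with probability $O(\sqrt\mu)$, and showed that the square root cannot be improved. Their protocol takes $2n$ rounds. \citet{SV} showed that a slightly weaker guarantee, $O(\sqrt{\mu+\delta})$ for a constant $\delta>0$, is available in $2\log^*n+O(1)$ rounds.\footnote{Here $\log^*z$ is the number of times that $\log_2$ must be applied to $z$ to obtain a number that is at most~$1$.} They also proved that any nontrivial guarantee requires $\log^*n-\log^*\log^*n-O(1)$ rounds. The weaker guarantee does not distinguish an exponentially small target from a target of density $\delta$. For the optimal guarantee, the number of rounds has, to our knowledge, remained undetermined between roughly $\log^*n$ and a multiple of $n$.

Our main result closes this gap: a linear number of rounds is necessary. We obtain it from the trade-off for every number of rounds $r\ge3$. If every target set is to be hit with probability at most $C\sqrt\mu$, then the best value of $C$ is
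\[ N^{1/(4r-6)}, \]
up to a constant factor when $r$ is fixed, and up to a factor that is logarithmic in this quantity in general. The value is attained by a protocol in which one player cuts the remaining items into equal parts, the other chooses a part, and the players then exchange roles. The lower bound holds for all protocols, however long their messages are.

We also show that relaxing the guarantee shortens the protocol sharply. Table~\ref{tab} lists the three regimes.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Cheater's probability of success & Optimal number of rounds & \\
\midrule
$O(\sqrt\mu)$ for all $\mu$ & $\Theta(n)$ & Theorem~\ref{thm:main}\\[2pt]
$O(\mu^\alpha)$ for all $\mu$, where $0<\alpha<\frac12$ & $\log n\big/\log\frac{1-\alpha}{\alpha}\pm O(1)$ & Theorem~\ref{thm:power}\\[2pt]
a constant, for a small constant $\mu$ & $\log^*n\pm O(1)$ & Theorem~\ref{thm:logstar}\\
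\bottomrule
\end{tabular}
\caption{Selection of an $n$-bit string by two players. In all three rows the previous lower bound was $\log^*n-\log^*\log^*n-O(1)$.}
\label{tab}
\end{table}

Section~\ref{sec:app} describes settings in which the density of the target is unknown, and Section~\ref{sec:lit} reviews earlier work. Section~\ref{sec:model} defines protocols and their guarantees. Section~\ref{sec:main} states the main result and explains why it holds. Section~\ref{sec:ext} treats weaker exponents, targets of a fixed density, and more than two players. Section~\ref{sec:conc} concludes. The proofs appear in the Appendix.

\section{Application to Lotteries and Proof Systems}\label{sec:app}

A guarantee that holds for all densities at once is useful when the designer cannot tell how rare the dangerous outcomes are. We describe two such settings.

\topic{Lotteries between Adversaries.}
Two parties to a dispute may agree to base its resolution on a random sample of records. An item is then an entire sample, and a party's target consists of the samples that err in her favor by a given margin. The density of the target falls rapidly as the margin grows. A bound of $C\sqrt\mu$ converts every tail estimate for an honest sample into a tail estimate for a manipulated one. A bound with additive slack leaves open the possibility of a grossly distorted sample with constant probability.

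\topic{Proof Systems.}
Random selection is used to replace the coins of a verifier by coins that the prover and the verifier generate together, in order to obtain zero-knowledge against dishonest verifiers \citep{DGW,GSV}. The prover's target is the set of challenges that she can answer although her claim is false. A bound of $C\sqrt\mu$ converts a soundness error of $\mu$ into an error of at most $C\sqrt\mu$, whatever $\mu$ may be. Our results show that a selection protocol with this universal property must be long. Short protocols have to accept a weaker bound or be tuned to the soundness error.

\section{Related Literature}\label{sec:lit}

The model, in which all communication is public and cheaters are computationally unbounded, is the full-information model of \citet{BL}.

The two closest papers are \citet{GGL} and \citet{SV}. In the protocol of the former, one player halves the remaining strings by a random linear equation and the other keeps one half. Our protocol is a version of theirs with larger cuts, and both follow the cut-and-choose pattern of fair division \citep{BT}. Our contribution on this side is the choice of the sizes of the cuts, together with an analysis whose loss does not grow with the number of rounds. We also use the product inequality behind their impossibility result (Lemma~\ref{lem:product} below). The lower bound of \citet{SV} tests a protocol against random target sets, as ours do. Their argument tracks sets that a player can force with high probability, and we refine it in the proof of Theorem~\ref{thm:logstar}. Our main lower bound instead tracks the small probabilities with which single items can be forced, at all scales at once.

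\citet{GVZ} obtain selection protocols with about $\log^*N$ rounds for many players, including dishonest majorities, and \citet{BCK} obtain two-player protocols with $O(\log^*n)$ rounds whose outcome has Shannon entropy $n-O(1)$. For leader election and collective coin flipping, the known protocols and lower bounds are of order $\log^*$ of the number of players; see \citet{Feige}, \citet{RZ}, and, for recent results, \citet{CGRS}.

A related task is interactive hashing \citep{NOVY}, in which a sender must not steer two outputs into a sparse set. Hashing several bits at a time saves rounds at some cost in security \citep{DGW}, and a constant number of rounds suffices when a bound on the density is known \citep{DHRS}. \citet{HHRS} prove an $\Omega(n/\log n)$ lower bound on the number of rounds in black-box constructions of statistically hiding commitments. Their bound, like ours, reflects the fact that a short protocol must eliminate many possibilities in a single round. It concerns reductions from computational assumptions, whereas ours concerns the protocols themselves.

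\section{Model}\label{sec:model}

There is a set $U$ of $N\ge2$ \emph{items}, and there are two players, I and II. The \emph{density} of a set $T\subseteq U$ is $\mu(T)=|T|/N$.

\begin{definition}[Protocol]
An \emph{$r$-round protocol} is a finite rooted tree whose leaves all have depth $r$, such that
\begin{itemize}
\item internal nodes of even depth belong to Player~I, and those of odd depth to Player~II;
\item every internal node carries a probability distribution with full support on its children;
\item every leaf is labeled by an item.
\end{itemize}
\end{definition}

Play starts at the root. In each round, the owner of the current node selects a child. An \emph{honest} player draws the child from the prescribed distribution, and a \emph{cheater} selects it as she pleases. The \emph{outcome} is the label of the leaf that is reached.

\begin{remark}
Private randomness adds nothing to this model, because an honest player can draw each message from its conditional distribution given the public history. A missing or illegal message is replaced by a default one. Shorter protocols can be padded with nodes that have one child. If both players speak in every round, and a cheater may wait for the honest message, then $r$ such rounds can be arranged as $r+1$ alternating messages without helping the cheater. Our lower bounds therefore cover that convention as well.
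\end{remark}

For a node $v$ and an item $a$, let $P_v(a)$ be the probability that honest play from $v$ has outcome $a$.

\begin{definition}[Forcing probability]
For a player $i$, a node $v$, and a set $T\subseteq U$, the \emph{forcing probability} $F^i_v(T)$ is the largest probability of an outcome in $T$ that player $i$ can attain from $v$ against an honest opponent. We write $F^i_v(a)$ for $F^i_v(\{a\})$, and omit $v$ when it is the root.
\end{definition}

Thus $F^i_v(T)$ is the maximum of its values at the children of $v$ when $v$ belongs to player $i$, and their average under the prescribed distribution otherwise.

\begin{definition}[Resilience]
A protocol is \emph{$(C,\alpha)$-resilient} if
\[ F^i(T)\le C\mu(T)^\alpha,\qquad \forall T\subseteq U,\ \forall i\in\{I,II\}. \]
We denote by $C^*(N,r)$ the infimum of the numbers $C$ for which a $(C,\frac12)$-resilient $r$-round protocol on $N$ items exists.
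\end{definition}

\begin{example}[Adding Numbers]
Each player announces a random number, and the outcome is their sum modulo $N$. The player who speaks last can force any item. The protocol is therefore $(C,\frac12)$-resilient only for $C\ge\sqrt N$.
\end{example}

\begin{example}[Iterated Cut-and-Choose]\label{ex:cut}
Fix integers $q_1,\dots,q_m\ge2$, and write $M_j=q_1\cdots q_j$ and $M_0=1$. Suppose that $M_m\ge N$, and distribute $M_m$ \emph{tickets} among the items as evenly as possible. There are $m$ stages, numbered backward from $m$ to $1$. At the start of stage $j$ there remain $M_j$ tickets. One player cuts them into $q_j$ parts of equal size, and the other chooses the part that remains. An honest player cuts and chooses uniformly at random. The outcome is the item that holds the last ticket.

Player~I cuts first, and the player who chooses at one stage cuts at the next. A choice and the following cut form one message, so the protocol has $m+1$ rounds. Since no item holds more than $2M_m/N$ tickets, a target of density $\mu$ holds at most a fraction $2\mu$ of the tickets.
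\end{example}

\section{Minimizing Influence}\label{sec:main}

The exponent $\frac12$ is singled out by the following inequality, which goes back to \citet{GGL}.

\begin{lemma}[Product inequality]\label{lem:product}
For every node $v$ and every item $a$,
\[ F^I_v(a)\,F^{II}_v(a)\ge P_v(a). \]
\end{lemma}

Some item has honest probability at least $1/N$, and so one of the players can force it with probability at least $1/\sqrt N$. Hence no exponent above $\frac12$ is possible with a bounded constant. Our main result gives the best constant for the exponent $\frac12$ as a function of the number of rounds.

\begin{theorem}[The trade-off between rounds and influence]\label{thm:main}
Let $N\ge2$ and $r\ge3$, and put $K=N^{1/(4r-6)}$. Then
\[ \frac{K}{1200\,\min\{r,\,1+\ln K\}}\ \le\ C^*(N,r)\ \le\ 8K. \]
The upper bound is attained by iterated cut-and-choose.
\end{theorem}

In particular, $C^*(N,r)=\Theta(N^{1/(4r-6)})$ for every fixed $r\ge3$. At the other end of the range, let $N=2^n$. Since $1+\ln K\le2\sqrt K$, a $(C,\frac12)$-resilient protocol with $r\ge3$ rounds must satisfy
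\[ 4r-6\ \ge\ \frac{n}{2\log_2(2400\,C)}. \]
Together with the upper bound, this shows that for $C\ge16$ the optimal number of rounds is $\Theta(1+n/\log C)$. The protocol of \citet{GGL} therefore uses the optimal number of rounds up to a constant factor.

\begin{remark}[Additive slack]
Suppose that a protocol guarantees $C\sqrt{\mu+\delta}$, where $1/N\le\delta\le1/2$. Merge the items, as evenly as possible, into $\lfloor1/\delta\rfloor$ classes. A nonempty set of classes of density $\mu$ satisfies $\mu\ge\delta$, and its union has density at most $2\mu$. The induced protocol on classes is thus $(\sqrt3\,C,\frac12)$-resilient. For constant $C$, it follows that $\Omega(\log(1/\delta))$ rounds are needed. The additive slack in the protocol of \citet{SV} is therefore unavoidable.
\end{remark}

\begin{remark}[Efficiency]\label{rem:eff}
In the proof of the upper bound every $q_j$ is a power of two. The tickets can be taken to be binary vectors, and a cut to be the partition of the current affine space into the cosets of a random subspace. The proof applies to this version without change, and the players then run in time polynomial in $\log N$ and $r$. If $N$ is a power of two, the honest outcome is exactly uniform.
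\end{remark}

To see where the exponent $4r-6$ comes from, follow an honest play, and suppose that after $j$ rounds there are $N_j$ equally likely outcomes. A random target of density $1/N_j$ has a good chance of containing one of them. Resilience therefore limits the probability $f_j$ with which the player about to move can force a typical one:
\[ f_j\lesssim \frac{C}{\sqrt{N_j}}. \]
By Lemma~\ref{lem:product}, her opponent can force the same item with probability at least $1/(N_jf_j)$. The opponent could already do so one round earlier, since that move was hers. Hence
\[ \frac1{N_j}\le f_{j-1}f_j\lesssim\frac{C^2}{\sqrt{N_{j-1}N_j}}, \]
so a round divides the number of outcomes by at most about $C^4$. The last player can force any outcome that remains, which gives $N_{r-1}\lesssim C^2$. Thus $N_1\lesssim C^{4r-6}$. Finally, nothing is gained by eliminating items in the first round, because Player~I can fix her first message and take a target that lies among the surviving items.

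In a general protocol the outcomes are not equally likely, the pace of elimination is random, and resilience restricts the later nodes only on average. Bounding the exceptions separately for each round and each density would lose a factor that grows with $n$, and would say nothing when $C$ is constant. The proof avoids this loss through a maximal inequality (Lemma~\ref{lem:max}), which controls all rounds at once by letting the cheater wait for a favorable moment.

\section{Extensions}\label{sec:ext}

\subsection{Weaker Exponents}

When $\alpha<\frac12$, the calculation above gives $N_{j-1}\lesssim N_j^{(1-\alpha)/\alpha}$. A round can now eliminate a constant fraction of the remaining \emph{bits}. The next theorem shows that this rate is exactly right.

\begin{theorem}\label{thm:power}
Let $0<\alpha<\frac12$ and $\lambda=(1-\alpha)/\alpha$. There is a constant $C_\alpha$ such that, for every $C\ge C_\alpha$, the least number of rounds of a $(C,\alpha)$-resilient protocol on $N$ items is
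\[ \log_\lambda\log_2N\pm O(1), \]
where the additive constant depends only on $\alpha$ and $C$.
\end{theorem}

For example, the guarantee $O(\mu^{1/3})$ for $n$-bit strings takes $\log_2n\pm O(1)$ rounds. Any decrease in the exponent below $\frac12$ thus shortens the protocol exponentially, but no positive exponent is compatible with $o(\log n)$ rounds.

\subsection{Targets of a Fixed Density}

Call a protocol \emph{$(\mu,\varepsilon)$-safe} if neither player can force a set of density at most $\mu$ with probability greater than $\varepsilon$. This is the requirement to which the lower bound of \citet{SV} applies. We remove the term $\log^*\log^*n$ from their bound.

\begin{theorem}\label{thm:logstar}
Fix $\varepsilon\in(0,1)$.
\begin{enumerate}
\item[i.] For every fixed $\mu\in(0,1)$, a $(\mu,\varepsilon)$-safe protocol has at least $\log^*N-O(1)$ rounds.
\item[ii.] There is $\mu>0$ for which $(\mu,\varepsilon)$-safe protocols with $\log^*N+O(1)$ rounds exist.
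\end{enumerate}
\end{theorem}

Part (ii) is essentially contained in \citet{SV} and \citet{GVZ}. We include a short proof to show that iterated cut-and-choose is optimal in this regime too. The three rows of Table~\ref{tab} differ only in how fast the numbers $q_j$ grow.

\subsection{More than Two Players}

Suppose that there are $g\ge2$ players, and that each internal node may belong to any one of them. Define $F^i_v$ and resilience as before, with all players other than $i$ honest. The largest exponent that can be hoped for is now $1-1/g$ \citep{GGL}.

\begin{theorem}\label{thm:many}
Fix $g\ge2$, $C\ge1$, and $0<\alpha\le1-1/g$, and put $\lambda=(g-1)(1-\alpha)/\alpha$. Consider a $(C,\alpha)$-resilient protocol for $g$ players with $r$ messages.
\begin{enumerate}
\item[i.] If $\alpha<1-1/g$, then $r\ge\log_\lambda\log_2N-O(1)$.
\item[ii.] If $\alpha=1-1/g$, then $r=\Omega(\log N)$.
\end{enumerate}
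\end{theorem}

The theorem also applies to coalitions. If a protocol for $\ell$ players withstands every coalition of $\lceil\ell/g\rceil$ players, divide the players into $g$ groups and regard each group as a single player. A round in which everybody speaks becomes $g$ messages. Hence, against any constant fraction of cheaters, however small, a guarantee $O(\mu^\alpha)$ for all densities requires $\Omega(\log n)$ rounds. An honest majority does not bring the number of rounds down to $O(\log^*n)$.

\section{Conclusion}\label{sec:conc}

We have determined how long two adversaries must talk in order to draw a random item. The optimal guarantee $O(\sqrt\mu)$ requires a number of rounds that is linear in the length of the outcome. A smaller power of $\mu$ requires a logarithmic number, and protection against targets of one fixed density requires an iterated logarithm. In each case it suffices for the players to take turns cutting and choosing.

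Two finer questions remain. The bounds of Theorem~\ref{thm:main} differ by a factor of order $\min\{r,1+\ln K\}$, which is unbounded when both $r$ and $K$ grow. And for more than two players we have proved only lower bounds.

\begin{thebibliography}{99}

\bibitem[Ben-Or and Linial(1985)]{BL}
Ben-Or, M., and N. Linial. 1985. ``Collective Coin Flipping, Robust Voting Schemes and Minima of Banzhaf Values.'' \emph{Proceedings of FOCS}.

\bibitem[Brams and Taylor(1996)]{BT}
Brams, S. J., and A. D. Taylor. 1996. \emph{Fair Division: From Cake-Cutting to Dispute Resolution}. Cambridge University Press.

\bibitem[Buhrman et~al.(2007)]{BCK}
Buhrman, H., M. Christandl, M. Kouck\'y, Z. Lotker, B. Patt-Shamir, and N. Vereshchagin. 2007. ``High Entropy Random Selection Protocols.'' \emph{Proceedings of APPROX--RANDOM}.

\bibitem[Chattopadhyay et~al.(2025)]{CGRS}
Chattopadhyay, E., M. Gurumukhani, N. Ringach, and R. A. Servedio. 2025. ``Improved Bounds for Coin Flipping, Leader Election, and Random Selection.'' arXiv:2504.01856.

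\bibitem[Damg{\aa}rd, Goldreich, and Wigderson(1994)]{DGW}
Damg{\aa}rd, I., O. Goldreich, and A. Wigderson. 1994. ``Hashing Functions Can Simplify Zero-Knowledge Protocol Design (Too).'' BRICS Report RS-94-39.

\bibitem[Ding et~al.(2007)]{DHRS}
Ding, Y. Z., D. Harnik, A. Rosen, and R. Shaltiel. 2007. ``Constant-Round Oblivious Transfer in the Bounded Storage Model.'' \emph{Journal of Cryptology} 20(2).

\bibitem[Feige(1999)]{Feige}
Feige, U. 1999. ``Noncryptographic Selection Protocols.'' \emph{Proceedings of FOCS}.

\bibitem[Goldreich, Goldwasser, and Linial(1998)]{GGL}
Goldreich, O., S. Goldwasser, and N. Linial. 1998. ``Fault-Tolerant Computation in the Full Information Model.'' \emph{SIAM Journal on Computing} 27(2): 506--544. Preliminary version in FOCS 1991.

\bibitem[Goldreich, Sahai, and Vadhan(1998)]{GSV}
Goldreich, O., A. Sahai, and S. Vadhan. 1998. ``Honest-Verifier Statistical Zero-Knowledge Equals General Statistical Zero-Knowledge.'' \emph{Proceedings of STOC}.

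\bibitem[Gradwohl, Vadhan, and Zuckerman(2006)]{GVZ}
Gradwohl, R., S. Vadhan, and D. Zuckerman. 2006. ``Random Selection with an Adversarial Majority.'' \emph{Proceedings of CRYPTO}, 409--426.

\bibitem[Haitner et~al.(2015)]{HHRS}
Haitner, I., J. J. Hoch, O. Reingold, and G. Segev. 2015. ``Finding Collisions in Interactive Protocols: Tight Lower Bounds on the Round and Communication Complexities of Statistically Hiding Commitments.'' \emph{SIAM Journal on Computing} 44(1).

\bibitem[Hoeffding(1963)]{Hoeffding}
Hoeffding, W. 1963. ``Probability Inequalities for Sums of Bounded Random Variables.'' \emph{Journal of the American Statistical Association} 58: 13--30.

\bibitem[Naor et~al.(1998)]{NOVY}
Naor, M., R. Ostrovsky, R. Venkatesan, and M. Yung. 1998. ``Perfect Zero-Knowledge Arguments for NP Using Any One-Way Permutation.'' \emph{Journal of Cryptology} 11(2).

\bibitem[Russell and Zuckerman(2001)]{RZ}
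Russell, A., and D. Zuckerman. 2001. ``Perfect Information Leader Election in $\log^*n+O(1)$ Rounds.'' \emph{Journal of Computer and System Sciences} 63(4).

\bibitem[Sanghvi and Vadhan(2008)]{SV}
Sanghvi, S., and S. Vadhan. 2008. ``The Round Complexity of Two-Party Random Selection.'' \emph{SIAM Journal on Computing} 38(2): 523--550. Preliminary version in STOC 2005.

\end{thebibliography}

\appendix

\section*{Proof of Lemma~\ref{lem:product}}

We prove the version for $g$ players,
\begin{equation}\label{eq:product}
\prod_{i=1}^gF^i_v(a)\ge P_v(a)^{g-1},
\end{equation}
by backward induction. At a leaf it is an equality. Let $v$ belong to player $i$, and let $c$ be an honestly drawn child. By H\"older's inequality and the induction hypothesis,
\[ \prod_{l}F^l_v(a)=\max_cF^i_c(a)\prod_{l\ne i}\E F^l_c(a)
\ge\Bigl(\E\prod_lF^l_c(a)^{1/(g-1)}\Bigr)^{g-1}\ge\bigl(\E P_c(a)\bigr)^{g-1}, \]
and $\E P_c(a)=P_v(a)$.

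\section*{Proof of Theorem~\ref{thm:main}}

We first establish a maximal inequality, then derive the lower bound from it, and finally analyze the protocol.

\subsection*{A maximal inequality}

The next lemma holds for any number of players.

\begin{lemma}\label{lem:max}
Fix a node $w$, a player $i$, a set $W\subseteq U$, and numbers $\tau,\mu>0$. Let $\rho$ be the probability that, in honest play from $w$, the outcome $u$ lies in $W$ and some node $v$ on the path satisfies
\[ F^i_v(u)\ge\tau\qquad\text{and}\qquad P_v(u)\le\mu. \]
Let $R$ contain each item of $W$ independently with probability $\min\{1,\mu\}$. Then
\[ \rho\le\frac3\tau\,\E F^i_w(R). \]
\end{lemma}

\noindent\emph{Proof.}
Say that an item $a\in W$ is \emph{marked at} $v$ if $v$ is the first node on the path from $w$ to $v$ at which $F^i_v(a)\ge\tau$ and $P_v(a)\le\mu$. Along any path, each item is marked at most once. Let $w_0=w,w_1,\dots$ be the honest path, drawn independently of $R$, and put
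\[ Z_j=\sum_{a\text{ marked at }w_j}P_{w_j}(a),\qquad Z=\sum_jZ_j. \]
Given $w_j$, the number $Z_j$ is the probability that the outcome is an item marked at $w_j$. These events are disjoint for different $j$. Hence $\E Z=\rho$ and $\E[\sum_{l\ge j}Z_l\mid w_j]\le1$. It follows that
\[ \E Z^2\le2\sum_j\E\Bigl[Z_j\sum_{l\ge j}Z_l\Bigr]\le2\rho. \]

An item $a$ that is marked at $w_j$ belongs to $R$ with probability at least $P_{w_j}(a)$. Given the path, the set $R$ therefore contains a marked item with probability at least $1-e^{-Z}\ge Z/(1+Z)$. By the Cauchy--Schwarz inequality,
\[ \rho^2\le\E\Bigl[\frac Z{1+Z}\Bigr]\,\E[Z(1+Z)]\le3\rho\,\E\Bigl[\frac Z{1+Z}\Bigr]. \]
So, with probability at least $\rho/3$, some item of $R$ is marked along the path.

Let player $i$, who knows $R$, play honestly until an item of $R$ is marked, and from then on play optimally for that item. On average over $R$, the outcome lies in $R$ with probability at least $\tau\rho/3$. \hfill$\square$

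\bigskip
If the protocol is $(C,\alpha)$-resilient with $\alpha\le1$, $w$ is the root, and $W=U$, then Jensen's inequality gives
\begin{equation}\label{eq:max}
\rho\le\frac{3C\mu^\alpha}{\tau}.
\end{equation}

\subsection*{The lower bound}

Fix a $(C,\frac12)$-resilient protocol with $r\ge3$ rounds. Let $v_0,\dots,v_r$ be the honest path and $u$ its outcome. Put
\[ p_j=P_{v_j}(u),\qquad x_j=-\ln p_j,\qquad \kappa=\ln K, \]
so that $x_r=0$ and $\ln N=(4r-6)\kappa$. For $1\le j\le r-1$, let $f_j=F^i_{v_j}(u)$, where $i$ is the owner of $v_j$. The owner of $v_{j-1}$ can move to $v_j$. Together with Lemma~\ref{lem:product}, this gives
\begin{equation}\label{eq:chain}
f_{r-1}=1,\qquad\text{and}\qquad f_{j-1}f_j\ge p_j\quad\text{for }2\le j\le r-1.
\end{equation}

\step{Step 1: Accounting for the first round.}

For a child $v$ of the root and an integer $d\ge1$, let
\[ W_d(v)=\{a\in U: e^d\le NP_v(a)<e^{d+1}\}, \]
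and let $W_0(v)=\{a\in U:NP_v(a)<e\}$. These sets partition $U$, and $\mu(W_d(v))\le e^{-d}$ for every $d\ge0$. Let $E_d$ be the event that $u\in W_d(v_1)$. Until Step~5 we fix $d$ and bound the probability of $E_d$. Define
\[ L=\kappa-1+\frac d{10},\qquad\theta=Ce^{-L},\qquad
L_j=\begin{cases}L&\text{if $j$ is odd,}\\ L-d/2&\text{if $j$ is even.}\end{cases} \]
We claim that for each of the two parities, with $j$ ranging over the indices of that parity in $\{1,\dots,r-1\}$,
\begin{equation}\label{eq:parity}
\Pr\bigl[E_d,\text{ and some $j$ has }f_j\ge\tau\text{ and }p_j\le\mu\bigr]\le\frac{3\theta e^{L_j}\sqrt\mu}{\tau}.
\end{equation}
For odd $j$ we have $\theta e^{L_j}=C$, and the claim follows from Eq.~\eqref{eq:max} for Player~II. For even $j$, condition on $v_1$ and apply Lemma~\ref{lem:max} to Player~I, with $w=v_1$ and $W=W_d(v_1)$. Since Player~I owns the root,
\[ \E F^I_{v_1}(R)\le\E F^I(R)\le C\sqrt{e^{-d}\mu}=\theta e^{L_j}\sqrt\mu, \]
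and the claim follows again.

Let $b=\lfloor(r-1)/2\rfloor\ge1$ be the number of even indices in $\{2,\dots,r-1\}$. Then $4r-6\le8b+2\le10(2b-1)$, and therefore
\[ S:=2L_1+4\sum_{j=2}^{r-1}L_j=(4r-6)L-2bd\le\ln N-d-(4r-6). \]
On the event $E_d$ we thus have
\begin{equation}\label{eq:room}
x_1>\ln N-d-1\ge S+4r-7.
\end{equation}

\step{Step 2: Each level is unlikely to be exceptional.}

Call a real number $y$ \emph{exceptional} for a path if $E_d$ occurs and some $j\in\{1,\dots,r-1\}$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $f_j\ge e^{-y/2}$ and $x_j\ge y+2L_j$;
\item[(b)] $f_j\ge p_je^{y/2}$ and $x_j\le y-2L_j$.
\end{enumerate}
Fix $y$ and a parity. By Eq.~\eqref{eq:parity} with $\tau=e^{-y/2}$ and $\mu=e^{-y-2L_j}$, condition (a) contributes probability at most $3\theta$. Under condition (b), the integer $s=\lfloor y-2L_j-x_j\rfloor$ is nonnegative, and
\[ f_j\ge e^{-y/2+2L_j+s},\qquad p_j\le e^{-y+2L_j+s+1}. \]
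By Eq.~\eqref{eq:parity}, condition (b) contributes at most $\sum_{s\ge0}3\theta e^{(1-s)/2}<13\theta$. Adding the two parities,
\begin{equation}\label{eq:exc}
\Pr[y\text{ is exceptional}]\le32\theta,\qquad\forall y\in\mathbb R.
\end{equation}

\step{Step 3: $\Pr[E_d]\le32r\theta$.}

Put $y_r=0$, and $y_j=y_{j+1}+4L_j$ for $j=r-1,\dots,2$. Suppose that $E_d$ occurs and that none of $y_2,\dots,y_r$ is exceptional. We show by backward induction that $f_j\ge e^{-y_{j+1}/2}$ for $1\le j\le r-1$.

For $j=r-1$ this holds by Eq.~\eqref{eq:chain}. Suppose that it holds for some $j\ge2$. Since (a) fails at $y_{j+1}$,
\[ x_j<y_{j+1}+2L_j=y_j-2L_j. \]
Since (b) fails at $y_j$, it follows that $f_j<p_je^{y_j/2}$. By Eq.~\eqref{eq:chain}, $f_{j-1}>e^{-y_j/2}$, which completes the induction.

In particular $f_1\ge e^{-y_2/2}$. Since (a) fails at $y_2$, we obtain $x_1<y_2+2L_1=S$, contrary to Eq.~\eqref{eq:room}. Hence, on $E_d$, one of $r-1$ fixed numbers is exceptional, and the bound follows from Eq.~\eqref{eq:exc}.

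\step{Step 4: $\Pr[E_d]\le39(1+\kappa)\theta$.}

Suppose first that $L<d/2$. Player~I can move to any child $v$ of the root and then play honestly, so the honest probability of $W_d(v)$ from $v$ is at most $Ce^{-d/2}$. Hence $\Pr[E_d]\le Ce^{-d/2}\le\theta$.

Suppose now that $L\ge d/2$, so that all the $L_j$ are nonnegative. Consider a path in $E_d$ and a number $y\in(0,\ln N-d-1)$ that is not exceptional. Since $x_r<y<x_1$, there is $j\in\{2,\dots,r\}$ such that $x_j\le y<x_{j-1}$. If $f_{j-1}\ge e^{-y/2}$, then, as (a) fails,
\[ y\in(x_{j-1}-2L_{j-1},\,x_{j-1}). \]
Otherwise Eq.~\eqref{eq:chain} gives $j\le r-1$ and $f_j>p_je^{y/2}$. As (b) fails,
\[ y\in[x_j,\,x_j+2L_j). \]
The intervals of the first kind, for $2\le j\le r$, and those of the second kind, for $2\le j\le r-1$, have total length $S$. By Eq.~\eqref{eq:room}, the exceptional numbers in $(0,\ln N)$ therefore have Lebesgue measure at least $4r-7$ whenever $E_d$ occurs. Integrating Eq.~\eqref{eq:exc} over this interval,
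\[ \Pr[E_d]\le\frac{32\theta\ln N}{4r-7}=32\theta\kappa\,\frac{4r-6}{4r-7}\le39\kappa\theta. \]

\step{Step 5: Summing over $d$.}

Exactly one of the events $E_d$ occurs. By Steps~3 and~4,
\[ 1\le39\min\{r,1+\kappa\}\sum_{d\ge0}Ce^{1-\kappa-d/10}\le1200\min\{r,1+\kappa\}\,\frac CK, \]
which is the desired bound.

\subsection*{The upper bound}

Let $k$ be the least power of two that is at least $K^2$, so that $2\le k<2K^2$. Consider iterated cut-and-choose with $m=r-1\ge2$ stages, $q_1=k$, and $q_j=k^2$ for $j\ge2$. Then $M_j=k^{2j-1}$ for $j\ge1$, and $M_m\ge K^{4r-6}=N$. Fix a cheater and a target of density $\mu$, and call the tickets of the target \emph{winning}.

\step{Step 1: The effect of one stage.}

Consider a stage with $q$ parts that starts with $t$ winning tickets and ends with $t'$. If the honest player chooses, then $\E t'=t/q$, whatever the cut is.

If the cheater chooses, then the cut is honest, and two distinct tickets fall in the same part with probability at most $1/q$. This is also true of the linear cuts in Remark~\ref{rem:eff}. The numbers $t_1,\dots,t_q$ of winning tickets in the parts therefore satisfy
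\[ \E\sum_{l=1}^q\Bigl(t_l-\frac tq\Bigr)^2\le t+\frac{t(t-1)}q-\frac{t^2}q\le t. \]
Consequently,
\begin{equation}\label{eq:load}
\E t'\le\E\max_lt_l\le\min\Bigl\{t,\ \frac tq+\sqrt t\Bigr\}.
\end{equation}

\step{Step 2: A concave potential.}

Let $\Phi(t)=t$ for $0\le t\le4$, and $\Phi(t)=4\sqrt t-4$ for $t\ge4$. This function is increasing and concave, and
\[ \min\{t,2\sqrt t\}\le\Phi(t)\le\min\{t,4\sqrt t\}. \]
We claim that for $q\ge2$ and $t\ge0$,
\begin{equation}\label{eq:Phi}
\Phi\Bigl(\frac1q\min\Bigl\{t,\ \frac tq+\sqrt t\Bigr\}\Bigr)\le\frac{\Phi(t)}q.
\end{equation}
If $t\le4$, the left-hand side is at most $t/q$, as required. Let $t=\sigma^2$ with $\sigma>2$, and put $z=(\sigma/q)^2+\sigma/q$. It suffices to show that $q\Phi(z)\le4\sigma-4$. If $z\ge4$, then $\sqrt z\le\sigma/q+\frac12$ gives $q\Phi(z)\le4\sigma-2q\le4\sigma-4$. If $z<4$, then $\sigma/q<2$, and so
\[ q\Phi(z)=\frac{\sigma^2}q+\sigma\le\min\Bigl\{\frac{\sigma^2}2+\sigma,\ 3\sigma\Bigr\}. \]
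The first term in the minimum is at most $4\sigma-4$ when $2\le\sigma\le4$, and the second is when $\sigma\ge4$.

\step{Step 3: Induction over the stages.}

Let $V_j(t)$ be the cheater's largest probability of success when stage $j$ starts with $t$ winning tickets. We claim that if the cheater chooses at stage $j$, then
\[ V_j(t)\le k^{1-j}\Phi(t). \]
For $j=1$ we have $V_1(t)\le\min\{1,t\}\le\Phi(t)$. For $j=2$ we have $t\le k^3$, and hence $t/k^2\le\sqrt t$. Since the honest player chooses at stage $1$, Eq.~\eqref{eq:load} gives $V_2(t)\le\min\{t,2\sqrt t\}/k\le\Phi(t)/k$. For $j\ge3$, stages $j$ and $j-1$ both have $k^2$ parts. If $t''$ winning tickets remain after them, then the induction hypothesis, Jensen's inequality, Step~1, and Eq.~\eqref{eq:Phi} bound the probability of success by
\[ k^{3-j}\,\E\Phi(t'')\le k^{3-j}\,\Phi(\E t'')\le k^{1-j}\Phi(t). \]

Initially $t\le2\mu M_m$. If the cheater chooses at stage $m$, she succeeds with probability at most $4k^{1-m}\sqrt t$. Otherwise she chooses at stage $m-1$, and Jensen's inequality gives the bound $4k^{2-m}\sqrt{t/k^2}$, which is the same. Finally,
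\[ 4k^{1-m}\sqrt t=4\sqrt{\frac{kt}{M_m}}\le4\sqrt{2K^2\cdot2\mu}=8K\sqrt\mu. \]

\section*{Proof of Theorem~\ref{thm:power}}

The lower bound is the case $g=2$ of Theorem~\ref{thm:many}(i), which is proved below. For the upper bound we analyze cuts of arbitrary sizes. Let $w_0=w_1=1$, and $w_j=w_{j-2}/q_{j-1}$ for $j\ge2$. Let $b_1=1$, and $b_j=2^jw_j\ln q_j$ for $j\ge2$.

\begin{lemma}\label{lem:general}
In the protocol of Example~\ref{ex:cut}, a cheater hits a target of density $\mu$ with probability at most
\[ \sum_{j=1}^mb_j\min\{1,4\mu M_j\}. \]
\end{lemma}

\noindent\emph{Proof.}
Consider a stage $j\ge2$ at which the cheater chooses, and put $\eta=2^{-j}$. The number $t_l$ of winning tickets in a part is hypergeometric. Its moment generating function is at most that of the corresponding binomial variable \citep[Theorem~4]{Hoeffding}, so $\E e^{\eta t_l}\le\exp((e^\eta-1)t/q_j)$. We sum over the parts and take logarithms. Since $e^\eta-1\le\eta(1+\eta)$ and $t$ is an integer,
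\begin{equation}\label{eq:load2}
\E\max_lt_l\le(1+\eta)\frac t{q_j}+\frac{\ln q_j}\eta\min\{1,t\}.
\end{equation}

Let $H_j(z)=\sum_{l=1}^jb_l\min\{1,zM_l\}$ for $j\ge1$, let $H_0=H_1$, and let $c_j=\prod_{2\le l\le j}(1+2^{-l})<2$. Define $V_j$ as before, with $V_0(t)=t$ for $t\in\{0,1\}$. We claim that $V_j(t)\le H_j(c_jt/M_j)$ for every $j\ge0$ that has the parity of the stages at which the cheater chooses. This is clear for $j\le1$. For all such $j$ we also have $V_j(t)\le w_jt$, because the number of winning tickets never increases, and an honest choice at stage $l$ divides its expectation by $q_l$.

Let $j\ge2$. By induction, $V_{j-2}$ is bounded by
\[ G(t)=\min\bigl\{H_{j-2}(c_{j-2}t/M_{j-2}),\ w_{j-2}t\bigr\}. \]
The function $G$ is nondecreasing and concave, and vanishes at $0$. It is therefore subadditive. By Jensen's inequality and Eq.~\eqref{eq:load2},
\begin{align*}
V_j(t)&\le G\Bigl(\frac{(1+\eta)t}{q_jq_{j-1}}\Bigr)+G\Bigl(\frac{\ln q_j}{\eta q_{j-1}}\min\{1,t\}\Bigr)\\
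&\le H_{j-2}(c_jt/M_j)+b_j\min\{1,t\}\ \le\ H_j(c_jt/M_j).
\end{align*}
This proves the claim. Initially $t/M_m\le2\mu$. If the honest player chooses first, her choice preserves the expected fraction of winning tickets, and $H_{m-1}$ is concave. In both cases the cheater succeeds with probability at most $H_m(4\mu)$. \hfill$\square$

\bigskip
Fix an integer $\beta$ such that $2^{\alpha\beta}\ge4\lambda$, and a large integer $D$. Define
\[ e_{-1}=e_0=0,\qquad e_1=D,\qquad e_j=\lfloor\lambda e_{j-1}\rfloor-\beta j\quad(j\ge2). \]
For $j\ge1$ we have $D\ge e_j\lambda^{1-j}\ge D-\sum_{l\ge2}(\beta l+1)\lambda^{1-l}$. If $D$ is large enough in terms of $\alpha$, it follows that $e_j\ge D\lambda^{j-1}/2$, and hence that $e_1<e_2<\cdots$.

Take $q_j=2^{e_j-e_{j-2}}$. Then $M_j=2^{e_j+e_{j-1}}$ and $w_j=2^{-e_{j-1}}$, so that for $j\ge2$,
\[ b_jM_j^\alpha\le2^je_j\,2^{\alpha(e_j-\lambda e_{j-1})}\le D\,(2\lambda\,2^{-\alpha\beta})^j\le D\,2^{-j}. \]
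Since $\min\{1,z\}\le z^\alpha$, Lemma~\ref{lem:general} shows that the protocol is $(C_\alpha,\alpha)$-resilient with $C_\alpha=4(2^D+D)$. The requirement $M_m\ge N$ is met with $m=\log_\lambda\log_2N+O(1)$.

\section*{Proof of Theorem~\ref{thm:logstar}}

We begin with Claim (i). As in \citet{SV}, we use the fact that a family of small sets either has many disjoint members or is met by one small set. We let the error that is allowed at a node depend on its height alone, and not on $r$.

\step{Step 1: Replacing a family by a bounded one.}

Let $\calA$ be a family of sets of at most $s$ items each, where $s\ge1$. Let $\nu,\gamma\in(0,1)$, let $R$ contain each item independently with probability $\nu$, and put $p=\lceil\nu^{-s}\ln(1/\gamma)\rceil$. Call a set $Z$ \emph{sufficient} if $Z\cup R$ contains a member of $\calA$ with probability at least $1-\gamma$. We claim that there is a family $\calK$ of at most $(sp)^s$ sufficient sets, each of size at most $s$, such that every member of $\calA$ contains a member of $\calK$.

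If $\calA$ is empty, take $\calK$ empty. Otherwise grow a tree from the root $Z=\emptyset$, in which the sufficient sets are the leaves. If $Z$ is not sufficient, then the sets $A\setminus Z$, for $Z\subseteq A\in\calA$, are nonempty. No $p$ of them are pairwise disjoint, because $(1-\nu^s)^p\le\gamma$. The union of a maximal disjoint collection of them has at most $sp$ items and meets them all. The children of $Z$ are the sets $Z\cup\{a\}$ with $a$ in this union. Each child is contained in a member of $\calA$, and each member of $\calA$ that contains $Z$ contains a child. A set of size $s$ in the tree belongs to $\calA$ and is a leaf. The leaves form the required family.

\step{Step 2: One of the players has a small certificate.}

Put $\eta=(1-\varepsilon)/2$ and $\eta_h=\eta(1-2^{-h})$. Let $R_1,R_2,\dots$ be independent random sets, where $R_h$ contains each item independently with probability $\nu_h=\mu2^{-h-2}$, and write $R^h=R_1\cup\dots\cup R_h$. For a node $v$ at distance $h$ from the leaves, call a set $X$ a \emph{certificate} of player $i$ at $v$ if
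\[ \E F^i_v(X\cup R^h)\ge1-\eta_h. \]
Define $s_0=1$ and
\[ p_h=\bigl\lceil\nu_h^{-s_{h-1}}\ln(2^h/\eta)\bigr\rceil,\qquad s_h=s_{h-1}(s_{h-1}p_h)^{s_{h-1}}. \]
We claim that for every such node $v$, and every partition of $U$ into two possibly empty sets $X_I$ and $X_{II}$, some player $i$ has a certificate at $v$ that is contained in $X_i$ and has size at most $s_h$.

At a leaf, the label forms such a certificate. Let $h\ge1$, and suppose by symmetry that Player~I owns $v$. Let $\calA$ consist of the sets of size at most $s_{h-1}$ that are certificates of Player~I at some child of $v$. Apply Step~1 with $R=R_h$ and $\gamma=\eta2^{-h}$.

Suppose that $X_I$ contains some $Z\in\calK$. With probability at least $1-\gamma$, the set $Z\cup R_h$ contains a certificate of Player~I at some child, and she can move to that child. Since $R^{h-1}$ is independent of $R_h$,
\[ \E F^I_v(Z\cup R^h)\ge(1-\gamma)(1-\eta_{h-1})\ge1-\eta_h. \]
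So $Z$ is the required certificate.

Otherwise the set $Y=X_{II}\cap\bigcup_{Z\in\calK}Z$ meets every member of $\calK$, and hence every member of $\calA$. Apply the induction hypothesis at each child to the partition $(U\setminus Y,Y)$. No member of $\calA$ lies in $U\setminus Y$, so $Y$ contains a certificate of Player~II at every child. Averaging over the children shows that $Y$ is a certificate of Player~II at $v$, and $|Y|\le s_h$.

\step{Step 3: Counting the rounds.}

By Step~2, there are a player $i$ and a set $X$ with $|X|\le s_r$ such that $\E F^i(X\cup R^r)\ge1-\eta$. The set $R^r$ contains each item independently with probability at most $\mu/4$. By Chebyshev's inequality, $\Pr[|R^r|>\mu N/2]<\eta$ once $N$ is large in terms of $\mu$ and $\eta$. If $s_r\le\mu N/2$, then some realization of $X\cup R^r$ has density at most $\mu$ and forcing probability greater than $1-2\eta=\varepsilon$. For large $N$, a safe protocol must therefore have $s_r>\mu N/2$.

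The integers $s_h$ are strictly increasing, so $h\le s_{h-1}$. Hence $\log_2s_h\le cs_{h-1}^3$, where $c$ depends only on $\mu$ and $\eta$. Choose $c'\ge1$ with $c'\ge3c+\log_2c'$. The numbers $z_h=c's_h^3$ satisfy $z_h\le2^{z_{h-1}}$. Thus $\log^*s_r\le r+O(1)$, and Claim (i) follows.

\bigskip
For Claim (ii), use Example~\ref{ex:cut} with a large constant $q_1$ and with $q_j=\lceil2^{\sqrt{q_{j-1}}}\rceil$. For $j\ge2$ we then have $q_j\ge64q_{j-1}$, $\ln q_j\le\sqrt{q_{j-1}}$, and $w_j\le1/q_{j-1}$. Hence
\[ \sum_{j\ge2}b_j\le\sum_{j\ge2}\frac{2^j}{\sqrt{q_{j-1}}}\le\frac6{\sqrt{q_1}}\le\frac\varepsilon2. \]
By Lemma~\ref{lem:general}, the protocol is $(\mu,\varepsilon)$-safe for $\mu=\varepsilon/(8q_1)$. The numbers $z_j=q_j^{1/4}$ satisfy $z_j\ge2^{z_{j-1}}$, so $m=\log^*N+O(1)$ stages suffice.

\section*{Proof of Theorem~\ref{thm:many}}

Define $v_j$, $u$, $p_j$, and $x_j$ as in the proof of Theorem~\ref{thm:main}, and write $F^i_j=F^i_{v_j}(u)$. All constants depend only on $g$, $C$, and $\alpha$. We have $x_r=0$. Since honest play is available to a cheater, $p_0\le CN^{-\alpha}$, that is,
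\begin{equation}\label{eq:top}
x_0\ge Y:=\alpha\ln N-\ln C.
\end{equation}
If player $i$ owns $v_{j-1}$, then $F^i_{j-1}\ge F^i_j$. By Eq.~\eqref{eq:product},
\begin{equation}\label{eq:chain2}
F^i_{j-1}\prod_{l\ne i}F^l_j\ge p_j^{g-1},\qquad1\le j\le r.
\end{equation}

\step{Claim (i): $\alpha<1-1/g$.}

Here $\lambda>1$. Fix a player $i$, an integer $s\ge0$, and a constant $c\ge1$. By Eq.~\eqref{eq:max} with $\mu=e^{-s}$ and $\tau=c(1+s)^2e^{-\alpha(s+1)}$, the probability that some $j$ has $\lfloor x_j\rfloor=s$ and $F^i_j\ge c(1+x_j)^2e^{-\alpha x_j}$ is at most $3Ce^\alpha/(c(1+s)^2)$. For large $c$, the sum of these bounds over $i$ and $s$ is less than $1$. Hence there is a path on which
\[ F^i_j<c(1+x_j)^2e^{-\alpha x_j},\qquad\forall i,j. \]
Substituting in Eq.~\eqref{eq:chain2} and taking logarithms,
\[ \alpha x_{j-1}\le\alpha\lambda x_j+2\ln(1+x_{j-1})+2(g-1)\ln(1+x_j)+g\ln c. \]
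Since $2\ln(1+x)\le\alpha x/2+O(1)$, this implies that $1+x_{j-1}=O(1+x_j)$, and hence that $\ln(1+x_j)=O(r-j)$. Using this estimate in the same inequality, we obtain $x_{j-1}\le\lambda x_j+O(r-j+1)$. Therefore
\[ x_0\le\sum_{j=1}^r\lambda^{j-1}\,O(r-j+1)=O(\lambda^r), \]
and the claim follows from Eq.~\eqref{eq:top}.

\step{Claim (ii): $\alpha=1-1/g$.}

Fix a constant $B>0$. Call $y$ \emph{exceptional} if some player $i$ and some index $j$ satisfy either
\[ F^i_j\ge e^{-\alpha y}\ \text{ and }\ x_j\ge y+B,\qquad\text{or}\qquad F^i_j\ge p_je^{y/g}\ \text{ and }\ x_j\le y-B. \]
Apply Eq.~\eqref{eq:max}, splitting the second case according to $s=\lfloor y-B-x_j\rfloor$. The probability that a fixed $y$ is exceptional is at most
\[ 3gC\Bigl(e^{-\alpha B}+\sum_{s\ge0}e^{\alpha-(B+s)/g}\Bigr), \]
which is at most $\frac12$ when $B$ is large. We may assume that $Y>0$. Then there is a path for which the non-exceptional numbers in $(0,Y)$ have measure at least $Y/2$.

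Let $y$ be such a number. By Eq.~\eqref{eq:top}, there is $j$ with $x_j\le y<x_{j-1}$. Let $i$ own $v_{j-1}$. By Eq.~\eqref{eq:chain2}, either $F^i_{j-1}\ge e^{-\alpha y}$, or some $l\ne i$ has $F^l_j\ge p_je^{\alpha y/(g-1)}=p_je^{y/g}$. In the first case $y$ is within $B$ of $x_{j-1}$, and in the second it is within $B$ of $x_j$. Hence $Y/2\le2Br$, and $r=\Omega(\log N)$.

\end{document}
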